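# Minimum Initial Credit and One-Counter Coverability in Near-Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the Minimum Initial Credit problem, every edge of a directed graph adds or removes an integer amount of energy. The task is to find, for each vertex, the least starting energy with which one can walk forever without dropping below zero. For general weights the best known running time was $\widetilde O(mn)$. We give a Las Vegas algorithm with expected time $O((m+n\log\log n)\log^4 n\log(nW))$, where $W$ bounds the absolute weights, and a deterministic near-linear time algorithm. We adapt the scaling and ball-carving approach to negative-weight shortest paths so that it makes progress on negative cycles instead of stopping at the first one.

The same method computes the coverability set of a one-dimensional vector addition system with states in near-linear time. It also computes shortest paths when the edges carry arbitrary monotone nonexpansive maps.

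## 1 Introduction

A system that stores a resource must never overdraw it. The basic model is a directed graph $G$ with $n$ vertices, $m$ edges and integer *gains* $g(e)\in[-W,W]$. A walk is *legal with credit* $k\in\mathbb Z_{\ge0}$ if $k+g(P)\ge0$ for each of its prefixes $P$. The *minimum initial credit* of a vertex is the least credit with which some infinite walk from that vertex is legal, or $\infty$ if there is none. This is the one-player case of energy games, a standard model in quantitative verification [CAHS03, BFLMS08].

Bouyer, Fahrenberg, Larsen, Markey and Srba [BFLMS08] showed that the problem is solvable in polynomial time. Chatterjee, Ibsen-Jensen and Pavlogiannis [CIP15] solve it in time $O(mn^2)$ by finding the vertices of credit zero one at a time. To our knowledge, the best bound for general weights is $\widetilde O(mn)$, due to Brim and Chaloupka [BC12]. For small weights, Forster, Skarlatos and de Vos [FSV23] obtained $\widetilde O(n^\omega W^\omega)$. All these bounds are at least quadratic, even on sparse graphs with gains in $\{-1,0,1\}$. The recent polynomial bounds for two-player games have much larger exponents (see [MPG26]).

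For shortest paths, the $O(mn)$ bound has fallen. Bernstein, Nanongkai and Wulff-Nilsen [BNW22] gave a near-linear time algorithm for Single-Source Shortest Paths (SSSP) with negative integer weights. Bringmann, Cassis and Fischer [BCF23] made it much faster. Forster et al. [FSV23] obtained near-linear time for energy games in which the *adversary* makes every move, but not for the case above.

The obstacle is that an SSSP algorithm stops when it meets one profitable cycle. Here there may be many such cycles, and whether a cycle is usable depends on the energy available. This leads to the question:

<p align="center"><i>Can minimum initial credits be computed in near-linear time?</i></p>

### 1.1 Our Results

We answer the question positively. Throughout, let
$$T(m,n,W)=(m+n\log\log n)\log^4 n\,\log(nW).$$

**Theorem 1 (Minimum Initial Credit).** *There is a Las Vegas algorithm that computes the minimum initial credits of all vertices, and an optimal outgoing edge for each vertex of finite credit, in expected time $O(T(m,n,W))$. In the same time one can compute the minimum initial credits when the walk must visit a given set $F\subseteq V$ infinitely often.*

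Randomness enters only through calls to an SSSP algorithm. With the deterministic algorithm of Haeupler, Jiang and Saranurak [HJS25], **all our algorithms become deterministic**, and $T(m,n,W)$ is replaced by $m\log^{O(1)}n\,\log(nW)$.

#### 1.1.1 One-Counter Coverability

The same graph can be read as a one-dimensional vector addition system with states (1-VASS). A *configuration* is a pair $(v,k)$ with $k\in\mathbb Z_{\ge0}$. An edge $(u,v)$ leads from $(u,k)$ to $(v,k+g(u,v))$, provided that the new counter is nonnegative. A configuration *covers* $(v,k)$ if it can reach $(v,k')$ for some $k'\ge k$.

Bellman–Ford-type algorithms decide coverability in time $O(mn)$. For two counters with unary updates, Künnemann, Mazowiecki, Schütze, Sinclair-Banks and Węgrzycki [KMSSW23] proved a conditional quadratic lower bound. They left open whether one counter admits a subquadratic algorithm. We obtain near-linear time, even for binary updates.

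**Theorem 2 (Coverability).** *Given a 1-VASS and a configuration $(q,k)$ with $k\le W$, a Las Vegas algorithm computes the following for all states $v$ in expected time $O(T(m,n,W))$:*

1. *the least $k'$ such that $(v,k')$ covers $(q,k)$, if there is one;*
2. *whether $v$ can be reached from $(q,k)$, and if so the supremum (possibly $\infty$) of the counter values with which it is reached.*

The second item describes the entire coverability set, so it also decides boundedness.

#### 1.1.2 Nonexpansive Edge Maps

Call a map $h:\{0,\dots,U\}\to\{0,\dots,U\}$ *monotone nonexpansive* if $h(x)\le h(x+1)\le h(x)+1$ for all $x<U$. Examples are truncated addition, rounded multiplication by a factor in $[0,1]$, and all minima, maxima and compositions of such maps.

**Theorem 3 (Nonexpansive Shortest Paths).** *Let $U\ge2$. Suppose that each edge $e$ carries a monotone nonexpansive map $h_e$ that can be evaluated in constant time, and let $b:V\to\{0,\dots,U\}$. A Las Vegas algorithm computes, for every vertex $v$, the minimum of $h_{e_k}(\cdots h_{e_1}(b(u))\cdots)$ over all vertices $u$ and all $u$-$v$-walks $e_1,\dots,e_k$. Its expected time is $O(T(m,n,U)\log U)$.*

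### 1.2 Technical Overview

#### 1.2.1 The Framework

All three theorems reduce to a shortest path problem in which labels cannot be pushed below given floors.

**Definition 4 (Floored SSSP).** An *instance* is a directed graph with integer edge weights $w$, integer *floors* $f(v)$ and integer *ceilings* $b(v)\ge f(v)$. A labeling $x:V\to\mathbb Z$ is *feasible* if $f\le x\le b$ and
$$x(v)\le\max\{f(v),\,x(u)+w(u,v)\}\qquad\text{for all edges }(u,v).\tag{1}$$
The labeling $f$ is feasible, and so is the pointwise maximum of two feasible labelings. Hence there is a greatest feasible labeling $x^*$, the *solution*. A vertex is *grounded* if $x^*(v)=f(v)$.

**Theorem 5 (Floored SSSP).** *If all weights, floors and ceilings lie in $[-W,W]$, a Las Vegas algorithm computes $x^*$ in expected time $O(T(m,n,W))$.*

Negative cycles are allowed, and each of them contains a grounded vertex. Once we know enough grounded vertices to meet every negative cycle, an ordinary shortest path computation remains. This observation underlies [CIP15]. Our task is to find these vertices in bulk.

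We follow the plan of [BCF23]. Scaling reduces the problem to *restricted* instances, whose negative weights are bounded by a constant. There it suffices to meet the cycles of mean below $-1$. We then halve a scale parameter $\kappa$ repeatedly, each time by carving balls of radius $O(\kappa)$ and running a few rounds of Dijkstra's algorithm. In [BCF23], $\kappa$ bounds the number of negative edges on certain paths. For us it bounds the error of the current labels.

#### 1.2.2 Ingredient 1: Negative Cycles as Progress

Ball carving leaves pieces whose vertices are close to each other. In [BCF23], a long nonpositive path in such a piece would close a cycle of small mean, which is a contradiction. We use the same closeness to draw a positive conclusion.

Fix a height $t$ and decompose only vertices whose floors are at most $t$. If a piece of diameter $\kappa/4$ contains a negative cycle, then one of its vertices is grounded. Therefore *every* vertex of the piece has $x^*\le t+\kappa/4$, and we need not know which one is grounded. If the piece has no negative cycle, we can run Dijkstra's algorithm in it. A vertex only matters at heights within $\kappa$ of its label, so it takes part in $O(1)$ decompositions.

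#### 1.2.3 Ingredient 2: Errors Are Forgotten

Fix a cycle of mean below $-1$. We compare our labels with the labels that this cycle would produce if its weights were slightly larger. The difference in weights is slack, and each relaxation along the cycle reduces the inherited error by the slack of the edge.

To bring the error at a vertex from $\kappa$ down to $\kappa/2$, it is therefore enough to follow the preceding $O(\kappa)$ units of length. This takes $O(\log^2n)$ sweeps over the pieces. A piece with a negative cycle *resets* the error to at most $\kappa/2$, so the errors from different pieces do not add up.

### 1.3 Open Problems

1. *Can the factor $\log(nW)$ be removed?* Our algorithm relies on scaling and is not strongly polynomial.
2. *What about a battery of bounded capacity?* This is the electric car problem of Dorfman, Kaplan, Tarjan and Zwick [DKTZ23]. Our results do not cover it, and Proposition 19 gives an obstacle to near-linear time.

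### 1.4 Outline

Section 2 collects notation and tools. Section 3 treats restricted instances, and Section 4 derives Theorem 5 by scaling. Section 5 proves Theorems 1 and 2. Section 6 proves Theorem 3 and discusses bounded batteries.

## 2 Preliminaries

**Directed Graphs.** Graphs may have loops. Among parallel edges only the best one matters, so we assume there are none. We take $n\ge2$ and $W\ge1$, and $m$ is an upper bound on the number of edges with $n\le m\le n^2$. Cycles are simple, while walks need not be. We write $G[U]$ for the subgraph induced by $U$.

**Potentials.** A *potential* for $w$ is a map $\phi:V\to\mathbb Z$ with $w(u,v)+\phi(u)-\phi(v)\ge0$ on all edges. If there is no negative cycle, the distances from an added source joined to all vertices form a potential. Thus the known SSSP algorithms give the following.

**Lemma 6 (Negative-Weight SSSP).** *For integer weights in $[-W,W]$, one can find a negative cycle or a potential*

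- *by a Las Vegas algorithm in expected time $O((m+n\log\log n)\log^2n\log(nW))$* [BCF23, Theorem 1], *and*
- *deterministically in time $m\log^{O(1)}n\,\log(nW)$* [HJS25].

**Relaxations.** Suppose each edge $e=(u,v)$ carries a map $h_e$ on $\mathbb Z\cup\{\infty\}$, and let $d$ be a labeling. The edge is *satisfied* if $d(v)\le h_e(d(u))$. To *relax* it is to set $d(v)\gets\min\{d(v),h_e(d(u))\}$. Unless stated otherwise, $h_e(x)=\max\{f(v),x+w(e)\}$. The following form of Dijkstra's algorithm is standard; compare [Knu77, DKTZ23].

**Lemma 7 (Dijkstra's Algorithm).** *Suppose that $h_e(x)\ge x+w(e)$ for all $e$ and $x$, and that a potential $\phi$ for $w$ is given. In time $O(m+n\log\log n)$ we can perform a sequence of relaxations after which all edges are satisfied.*

*Proof.* Repeatedly extract the remaining vertex $u$ of least key $d(u)-\phi(u)$ and relax its outgoing edges. We have $h_e(d(u))-\phi(v)\ge d(u)-\phi(u)$. So the extracted keys never decrease, and no label changes after its vertex is extracted. Thorup's priority queue [Tho03] gives the time bound. ∎

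**Floored Instances.** A labeling $d$ is *sound* if $x^*\le d\le b$.

**Lemma 8 (Basic Properties).**

- (a) *Relaxations preserve soundness. This remains true if they use weights larger than $w$.*
- (b) *Every negative cycle contains a grounded vertex.*
- (c) *For every $v$ there is a simple, possibly empty, $u$-$v$-path $P$ with $x^*(u)\in\{f(u),b(u)\}$ and $x^*(v)=x^*(u)+w(P)$.*
- (d) *If $x^*(v)<b(v)$, then some edge $(u,v)$ has $x^*(u)+w(u,v)\le x^*(v)$.*

*Proof.* Part (a) follows from (1) and monotonicity. For (b), if no vertex of a cycle is grounded, then $x^*(v)\le x^*(u)+w(u,v)$ on all its edges. Summing shows that its weight is nonnegative.

For (c), call an edge tight if $x^*(v)=x^*(u)+w(u,v)$. Let $S$ be the set of vertices that cannot be reached along tight edges from a vertex at its floor or ceiling. Every edge into a vertex $v\in S$ has $x^*(v)\le x^*(u)+w(u,v)$, and the inequality is strict if $u\notin S$. Hence adding $1$ to $x^*$ on $S$ preserves feasibility, and $S$ must be empty.

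For (d), if there were no such edge, we could add $1$ to $x^*(v)$. ∎

**Machine Model.** We use the word RAM with words of $\Theta(\log(nW))$ bits. Every number in our algorithms fits into $O(1)$ words.

## 3 Grounded Vertices in Restricted Instances

**Definition 9 (Restricted Instances).** An instance is *restricted* if all weights are at least $-5$ and all ceilings are $0$.

The goal of this section is the following theorem.

**Theorem 10 (Restricted Grounding).** *Given a restricted instance, we can compute a set $Z$ of grounded vertices that meets every cycle $C$ with $w(C)<-|C|$. The algorithm is Las Vegas and takes expected time $O((m+n\log\log n)\log^4n)$.*

We first construct the decomposition (Section 3.1), then make all numbers polynomially bounded (Section 3.2), and then give the algorithm (Section 3.3).

### 3.1 Decomposition for Restricted Instances

Define the *length* of an edge by $\ell(e)=w(e)+10$, so that $\ell(e)\ge\max\{5,|w(e)|\}$. In this section, distances and balls refer to $\ell$.

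Let $\operatorname{vol}(v)=\deg(v)+2\lceil m/n\rceil$, where $\deg$ counts incoming and outgoing edges, and extend this additively to sets. Then $4\le\operatorname{vol}(V)\le6m$. A family of sets of total volume $O(m)$ has $O(n)$ vertices and $O(m)$ incident edges, counted with multiplicity. Put $\Lambda=\lceil\log_2\operatorname{vol}(V)\rceil$, so that $2\le\Lambda=O(\log n)$.

We carve light and heavy balls as in [BNW22, BCF23]. To avoid random radii, we let the pieces overlap. That idea comes from the path covers of [HJS25] and the padded decompositions of Li [Li25]. We include a proof of the simple variant that we need.

**Lemma 11 (Decomposition).** *Given $U\subseteq V$ and $\lambda>0$, we can deterministically compute a sequence of clusters $K_1,\dots,K_r\subseteq U$ in time $O(\operatorname{vol}(U)\log^2n)$ such that:*

1. Diameter: *Any two vertices $u,v$ of a cluster have $\operatorname{dist}_{G[U]}(u,v)\le2\Lambda^2\lambda$.*
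2. Order: *For every walk $v_1,\dots,v_k$ in $G[U]$ of length at most $\lambda$, there are indices $j_1\le\dots\le j_k$ with $v_i\in K_{j_i}$.*
3. Size: $\sum_j\operatorname{vol}(K_j)\le16\operatorname{vol}(U)$.

*Proof.* We define a recursive procedure $\mathrm{Cover}(U)$, which returns nothing if $U=\emptyset$. Otherwise let $\mu=\operatorname{vol}(U)$ and pick any $c\in U$.

Let $A_i$ be the set of vertices at distance at most $i\lambda$ from $c$ in $G[U]$. Take the least $i\ge0$ with $\operatorname{vol}(A_{i+1})\le(1+1/\Lambda)\operatorname{vol}(A_i)$, and put $A=A_i$ and $A^+=A_{i+1}$. Since
$$2^\Lambda\ge\operatorname{vol}(A_i)\ge2(1+1/\Lambda)^i\ge2^{1+i/\Lambda},$$
we have $i+1\le\Lambda^2$. Define $B\subseteq B^+$ in the same way, using distances *to* $c$. Call $A$ or $B$ *light* if its volume is at most $\mu/2$.

Run the two Dijkstra searches in lock step. Stop as soon as one of them ends with a light ball, or when both have ended. Return the following sequence:

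- If we stopped with $A$ light: $\mathrm{Cover}(U\setminus A)$, then $\mathrm{Cover}(A^+)$.
- If we stopped with $B$ light: $\mathrm{Cover}(B^+)$, then $\mathrm{Cover}(U\setminus B)$.
- If neither is light: $\mathrm{Cover}(U\setminus A)$, then the cluster $A^+\cap B^+$, then $\mathrm{Cover}(A^+\setminus B)$.

*Diameter.* Each vertex of $A^+\cap B^+$ has distance at most $\Lambda^2\lambda$ both to and from $c$. These paths lie inside the original set $U$.

*Order.* Split a walk of length at most $\lambda$ just before its first vertex in $A$. The first part lies in $U\setminus A$ and the second in $A^+$; either part may be empty. Similarly, splitting just after the last vertex in $B$ gives a part in $B^+$ followed by a part outside $B$. In the third case we apply the first split, and then apply the second split to the part in $A^+$. The property follows by induction.

*Size.* Let $\gamma=4/\Lambda$. We show by induction that the output has volume at most $\mu^{1+\gamma}$, which is at most $16\mu$. If the light ball has volume $a$, its enlargement has volume $a^+\le(1+1/\Lambda)a\le\frac34\mu$. Since $(3/4)^4<1/e$,
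$$(a^+)^{1+\gamma}\le(1+1/\Lambda)(3/4)^\gamma a\mu^\gamma\le a\mu^\gamma.$$
The other call contributes at most $(\mu-a)\mu^\gamma$.

In the third case, the three sets have total volume at most
$$\mu+\operatorname{vol}(A^+\setminus A)+\operatorname{vol}(B^+\setminus B)\le(1+2/\Lambda)\mu.$$
Both recursive calls have volume below $\mu/2$, and $\mu/2\ge1$. So the output has volume at most $(1+2/\Lambda)\mu(\mu/2)^\gamma\le\mu^{1+\gamma}$, using $e^2<16$.

*Running time.* In the light case, the lock-step searches cost $O(a\log n)$. We copy the subgraph on the enlarged ball, delete the light ball from $U$ in place, and reset only the search data that we touched. Thus this case costs $a$ units, where a unit is $O(\log n)$ time. The third case costs $\mu$ units.

Let $L=\log_{4/3}\mu\ge1$. By induction and the estimates above, the total cost is at most $\mu^{1+\gamma}L$ units. Indeed, the light case gives $a+(\mu-a)\mu^\gamma L+a\mu^\gamma(L-1)$, and the third case gives $\mu+\mu^{1+\gamma}(L-1)$. ∎

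### 3.2 Compressing the Floors

**Lemma 12 (Small Numbers).** *It suffices to prove Theorem 10 for instances with weights in $[-5,5n]$ and floors of absolute value $O(n^3)$.*

*Proof.* An edge of weight above $5n$ lies on no negative cycle, so we delete it. This can only increase the solution. Hence every vertex that is grounded afterwards was grounded before.

Let $x^*$ be the solution after these deletions, and let $X=\{0\}\cup f(V)$. Let $J$ be the set of integers within distance $5n^2$ of $X$. Define $\pi:\mathbb Z\to\mathbb Z$ by $\pi(0)=0$ and
$$\pi(i)-\pi(i-1)=\begin{cases}1&\text{if }i\in J,\\0&\text{otherwise.}\end{cases}$$
Replace $f$ by $\pi\circ f$. The new floors have absolute value at most $|J|=O(n^3)$, and we compute them by sorting $X$.

By Lemma 8(c), each $x^*(u)$ is within distance $5n(n-1)$ of $X$. Therefore $\pi(x^*(u)+w(u,v))=\pi(x^*(u))+w(u,v)$ on every edge. As $\pi$ is monotone, $\pi\circ x^*$ is feasible for the new instance.

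If $v$ is grounded in the new instance, it follows that $\pi(x^*(v))=\pi(f(v))$. Since $\pi(f(v)+1)>\pi(f(v))$, this forces $x^*(v)=f(v)$. ∎

### 3.3 Proof of Theorem 10

**The Algorithm.** Assume the bounds of Lemma 12. Let $\kappa_0=O(n^3)$ be a power of two with $\kappa_0\ge\max\{1,\max_v|f(v)|\}$. Call a cluster $K$ *negative* if $G[K]$ contains a cycle of negative $w$-weight.

> **Algorithm 1:** Ground$(G,w,f)$
>
> Set $d\gets0$. For $\kappa=\kappa_0,\kappa_0/2,\dots,1$, perform the following *stage*.
>
> 1. For each integer multiple $t$ of $\kappa/8$, let
> $$V_t=\{v: f(v)\le t<d(v)\le t+\kappa\}.$$
> Apply Lemma 11 to each nonempty $V_t$ with $\lambda=\kappa/(8\Lambda^2)$. These sets and their clusters stay fixed during the stage.
> 2. Apply Lemma 6 to $G[K]$ for each cluster $K$ of each $V_t$. If $K$ is negative, set $d(v)\gets\min\{d(v),\lfloor t+\kappa/4\rfloor\}$ for all $v\in K$. Otherwise store the potential.
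> 3. Perform $40\Lambda^2$ *sweeps*. A sweep goes through all nonempty sets $V_t$ and processes the clusters of each in order. To process $K$:
>    - (i) relax every edge of $G$ whose head is in $K$;
>    - (ii) if $K$ is not negative, run Lemma 7 on $G[K]$.
>
> After the last stage, return $Z=\{v:d(v)=f(v)\}$.

**Lemma 13 (Soundness of Algorithm 1).** *The labeling $d$ is always sound. In particular, all vertices of $Z$ are grounded.*

*Proof.* Initially $d=b$. By Lemma 8(a), only Step 2 needs an argument. Let $K$ be a negative cluster of $V_t$, and let $v\in K$. By Lemma 8(b), some $z\in K$ has $x^*(z)=f(z)\le t$. By the diameter property, $G[V_t]$ contains a $z$-$v$-path of length at most $\kappa/4$.

All floors on this path are at most $t$, and $\ell\ge\max\{0,w\}$. By (1) and induction, the endpoint of each prefix $P$ of the path has $x^*\le t+\ell(P)$. Hence the integer $x^*(v)$ is at most $\lfloor t+\kappa/4\rfloor$. ∎

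To measure progress, fix a cycle $C$ with $w(C)<-|C|$. The next lemma provides reference labels on $C$. They are used only in the analysis.

**Lemma 14 (Reference Labels).** *There is a map $y:V(C)\to\mathbb R$ with $y\ge f$ such that $y(z)=f(z)$ for some $z\in V(C)$, and every edge $e=(u,v)$ of $C$ has slack*
$$s(e):=y(v)-y(u)-w(e)\ge\ell(e)/10.$$

*Proof.* Put $w'=w+\ell/10$. Since $\ell(C)<9|C|$, we have $w'(C)<0$. Let $C[u,v]$ be the path from $u$ to $v$ along $C$, which is empty if $u=v$. Define
$$y(v)=\max_{u\in V(C)}\bigl(f(u)+w'(C[u,v])\bigr).$$
Because $w'(C)<0$, each edge $(u,v)$ of $C$ has $y(v)=\max\{f(v),y(u)+w'(u,v)\}$. This gives both inequalities. If $y>f$ held everywhere, summing around $C$ would give $w'(C)=0$. ∎

**Lemma 15 (Progress of Algorithm 1).** *If $d\le y+\kappa$ on $C$ at the start of the stage with parameter $\kappa$, then $d\le y+\kappa/2$ on $C$ at its end.*

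*Proof.* Let $d_0$ be the labeling at the start of the stage. Labels never increase, so it suffices to consider a vertex $v$ of $C$ with $d_0(v)>y(v)+\kappa/2$.

Walk backwards from $v$ along $C$, possibly several times around. Stop on reaching a vertex with $d_0\le y+\kappa/2$, or as soon as the traversed edges have total slack at least $\kappa/2$. Every slack is at least $1/2$, so the walk does stop. Write it in forward direction as $v_0,v_1,\dots,v_k=v$, with edges $e_i=(v_{i-1},v_i)$. By construction, $s(e_2)+\dots+s(e_k)<\kappa/2$ and
$$y(v_i)+\kappa/2<d_0(v_i)\le y(v_i)+\kappa\qquad(1\le i\le k).\tag{2}$$

Define
$$\beta_0=\max\{\kappa/2,\ d_0(v_0)-y(v_0)\},\qquad\beta_i=\max\{\kappa/2,\ \beta_{i-1}-s(e_i)\}.$$
Since $\beta_0\le\kappa$, either stopping rule gives $\beta_k=\kappa/2$. Call an index $i$ *done* once $d(v_i)\le y(v_i)+\beta_i$. Index $0$ is done from the start, and an index that is done stays done. We must show that $k$ becomes done.

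*Claim 1: If $i-1$ is done and $e_i$ is satisfied or is then relaxed, then $i$ is done.* In both cases
$$d(v_i)\le\max\{f(v_i),\ y(v_{i-1})+\beta_{i-1}+w(e_i)\}\le y(v_i)+\max\{0,\ \beta_{i-1}-s(e_i)\}\le y(v_i)+\beta_i.$$

Now let $\sigma=\lambda/10$. Partition the indices $1,\dots,k$ into *segments* according to the value of $\lfloor(s(e_2)+\dots+s(e_i))/\sigma\rfloor$. There are at most $\kappa/(2\sigma)=40\Lambda^2$ segments. The edges between the vertices of one segment have total slack below $\sigma$, and hence total length below $\lambda$.

*Claim 2: For each segment there is a multiple $t$ of $\kappa/8$ such that all its vertices satisfy $v_i\in V_t$ and $t\le y(v_i)+\kappa/4$.* Along an edge, $y$ changes by $s(e)+w(e)$, and $|w|\le\ell$. So within a segment, $y$ varies by at most $\sigma+\lambda<\kappa/8$. Let $t$ be the least multiple of $\kappa/8$ that is at least the maximum of $y$ on the segment. Then
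$$f(v_i)\le y(v_i)\le t\le y(v_i)+\kappa/4.$$
Together with (2), this gives $t<d_0(v_i)\le t+\kappa$.

*Claim 3: If the index just before a segment is done at the start of a sweep, then the whole segment is done at its end.* By Claim 2, the segment is a walk in $G[V_t]$ of length below $\lambda$. The order property assigns its vertices to clusters $K_{j_i}$ of $V_t$ with nondecreasing indices. We show by induction that $i$ is done once this sweep has processed $K_{j_i}$. There are three cases.

- The cluster $K_{j_i}$ is negative. Then Step 2 already ensured $d(v_i)\le t+\kappa/4\le y(v_i)+\kappa/2$.
- The index $i$ is the first of the segment, or $j_{i-1}<j_i$. Then $i-1$ is done before $K_{j_i}$ is processed. Step 3(i) relaxes $e_i$, and Claim 1 applies.
- Otherwise $e_i$ is an edge of $G[K_{j_i}]$ and this cluster is not negative. After Step 3(ii), $i-1$ is done by induction and $e_i$ is satisfied. Again Claim 1 applies.

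By Claim 3, the first $p$ segments are done after $p$ sweeps. So $k$ is done after $40\Lambda^2$ sweeps. ∎

**Lemma 16 (Running Time of Algorithm 1).** *The algorithm runs in expected time $O((m+n\log\log n)\log^4n)$.*

*Proof.* There are $O(\log n)$ stages. In one stage, $v\in V_t$ requires $t\in[d(v)-\kappa,d(v))$, so each vertex lies in at most eight sets $V_t$. We form these sets by sorting, and Step 1 takes time $O(m\log^2n)$.

The clusters have total volume at most $128\operatorname{vol}(V)$. So together they have $O(n)$ vertices and $O(m)$ incident edges. The weights lie in $[-5,5n]$, and thus Step 2 takes expected time $O((m+n\log\log n)\log^3n)$. Each of the $O(\log^2n)$ sweeps takes time $O(m+n\log\log n)$. ∎

*Proof of Theorem 10.* By Lemmas 12, 13 and 16, it remains to show that $Z$ meets every cycle $C$ with $w(C)<-|C|$. Take $y$ and $z$ from Lemma 14. Initially $d=0\le f+\kappa_0\le y+\kappa_0$ on $C$. By Lemma 15, we finally have $d(z)\le y(z)+\frac12=f(z)+\frac12$. The label $d(z)$ is an integer and at least $f(z)$, so $z\in Z$. ∎

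## 4 Floored SSSP on General Instances

We now prove Theorem 5 by scaling [Gol95, BNW22, BCF23]. Call a labeling $d$ *$\alpha$-relaxed* if it is sound and
$$d(v)\le\max\{f(v),\ d(u)+w(u,v)+\alpha\}\qquad\text{for all edges }(u,v).$$
Let $E_d$ be the set of edges $(u,v)$ with $d(v)>f(v)$, and put $w_d(u,v)=w(u,v)+d(u)-d(v)$. If $d$ is $\alpha$-relaxed, then $w_d\ge-\alpha$ on $E_d$.

**Lemma 17 (One-Step Scaling).** *Let $\Delta\ge1$ be an integer. Given a $6\Delta$-relaxed labeling $d$, we can compute a $3\Delta$-relaxed labeling in expected time $O((m+n\log\log n)\log^4n)$.*

*Proof.* On the graph $(V,E_d)$, consider the instance with ceilings $0$ and
$$\hat w=\lceil w_d/\Delta\rceil+1,\qquad\hat f=\lfloor(f-d)/\Delta\rfloor.$$
It is restricted. Let $Z$ be the set given by Theorem 10.

We first show that the vertices of $Z$ are grounded in the original instance. Put $\xi=(x^*-d)/\Delta\le0$. Define $\hat x(v)=\hat f(v)$ if $v$ is grounded in the original instance, and $\hat x(v)=\lceil\xi(v)\rceil$ otherwise. In both cases $\lceil\xi(v)\rceil-1\le\hat x(v)\le0$.

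If $v$ is not grounded, then $\hat x(v)>\hat f(v)$. Moreover, every edge $(u,v)$ then has $\xi(v)\le\xi(u)+w_d(u,v)/\Delta$, and hence
$$\hat x(v)\le\lceil\xi(u)\rceil+\lceil w_d(u,v)/\Delta\rceil\le\hat x(u)+\hat w(u,v).$$
So $\hat x$ is feasible for the restricted instance. Each $z\in Z$ therefore has $\hat x(z)=\hat f(z)$, which means that $z$ is grounded in the original instance.

Let $E'$ consist of the edges of $E_d$ whose heads are not in $Z$. By Theorem 10, the weights $\hat w+1$ have no negative cycle in $E'$. They are at least $-4$, so the same holds for $\min\{\hat w+1,5n\}$. Compute a potential $\psi$ for the latter weights by Lemma 6. Since $\Delta(\hat w+1)\le w_d+3\Delta$, the map $\phi=d+\Delta\psi$ is a potential for $w+3\Delta$ on $E'$.

Keeping $\phi$ fixed, set $d(z)\gets f(z)$ for all $z\in Z$. Then run Lemma 7 on $E'$ with weights $w+3\Delta$. Both steps preserve soundness. Afterwards the edges of $E'$ obey the required inequality, and every other edge has its head at its floor. ∎

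*Proof of Theorem 5.* Multiply all weights, floors and ceilings by $4n$. By Lemma 8(c) the new solution is divisible by $4n$, so it equals $4n$ times the old solution.

Let $\Delta_0$ be the least power of two that is at least $4nW$. The labeling $d=b$ is $6\Delta_0$-relaxed. Apply Lemma 17 for $\Delta=\Delta_0,\Delta_0/2,\dots,1$. After these $O(\log(nW))$ steps, $d$ is $3$-relaxed.

Now every cycle in $E_d$ has weight at least $-3n$. Its weight is a multiple of $4n$, so it is nonnegative. Compute a potential for $w$ on $E_d$ by Lemma 6, and run Lemma 7 on these edges. The resulting labeling is sound and feasible, and hence equal to $x^*$. ∎

## 5 Initial Credit and Coverability

We return to a graph with gains $g$. Legal walks correspond to floored labels on the reversed graph, as in the reversal argument of [DKTZ23].

**Lemma 18 (Credits as Labels).** *Let $b:V\to\mathbb Z_{\ge0}$. Reverse every edge $e$, give it weight $-g(e)$, and use floors $0$ and ceilings $b$. Then $x^*(u)$ is the least $k$ such that $(u,k)$ covers $(v,b(v))$ for some vertex $v$.*

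*Proof.* Call this least value $c(u)$. The empty walk shows that $c\le b$. Taking the edge $(u,v)$ first shows that $c(u)\le\max\{0,c(v)-g(u,v)\}$. So $c$ is feasible, and $c\le x^*$.

Conversely, consider a sequence of steps $(v_0,k_0),\dots,(v_r,k_r)$ with $k_r\ge b(v_r)$. Then $x^*(v_r)\le k_r$. By (1), $x^*(v_{i+1})\le k_{i+1}$ implies $x^*(v_i)\le\max\{0,k_i\}=k_i$. Hence $x^*\le c$. ∎

### 5.1 Minimum Initial Credit

*Proof of Theorem 1.* We treat a general set $F$; the basic problem is the case $F=V$. Call an infinite legal walk *winning* if it visits $F$ infinitely often. Let $N=n+1$, and define perturbed gains
$$g'(u,v)=\begin{cases}Ng(u,v)+1&\text{if }u\in F,\\Ng(u,v)&\text{otherwise.}\end{cases}$$
Call a cycle *good* if $g'(C)>0$. Equivalently, either $g(C)>0$, or $g(C)=0$ and $C$ meets $F$. A *good lasso* is a simple path followed by one edge that closes a good cycle. It has at most $n$ edges.

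*Loop erasure.* Scan a walk that is legal under $g$ or under $g'$, maintaining a simple path. When the next edge closes a cycle, stop if the cycle is good, and erase it otherwise. Erased cycles have nonpositive gain under both $g$ and $g'$. So the retained walk stays legal with the same credit, and its final counter is at least that of the scanned prefix.

On a winning walk, the scan must stop. Suppose it does not. The retained path gains at most $nW$ and the counter stays nonnegative, so only finitely many erased cycles have negative gain. All other erased cycles avoid $F$. Since fewer than $n$ edges are retained at any time, the walk visits $F$ only finitely often, a contradiction.

*Infinite credits.* Call a strongly connected component *good* if it contains both a vertex of $F$ and a good cycle. A winning walk eventually stays in one component, which is good by loop erasure. Conversely, a good component contains a closed walk through $F$ of nonnegative gain. This is either the good cycle itself, or a closed walk that repeats a positive cycle often enough.

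Hence a vertex has finite credit exactly if it can reach a good component. We identify these components by applying Lemma 6 with weights $-g'$, and delete all vertices of infinite credit. No winning walk uses them.

*Finite credits.* Let $L(u)$ and $L'(u)$ be the least credits with which some good lasso from $u$ is legal under $g$ and $g'$, respectively. By loop erasure, $L(u)$ is at most the minimum initial credit of $u$. In fact they are equal. If the cycle of a legal good lasso has gain zero, then repeating it wins. If its gain is positive, we repeat it until the counter reaches the finite credit of the current vertex.

Next, we have $L(u)=\lceil L'(u)/N\rceil$. A lasso that is legal under $g$ with credit $k$ is legal under $g'$ with credit $Nk$. If it is legal under $g'$ with credit $k'$, then every prefix $P$ has $k'+Ng(P)+n\ge0$, and therefore $-g(P)\le\lfloor(k'+n)/N\rfloor=\lceil k'/N\rceil$.

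It remains to compute $L'$. Let $W'=NW+1$, so that $L'\le nW'$. Apply Lemma 18 and Theorem 5 to the gains $g'$ with $b\equiv2nW'+1$. Repeating a good cycle reaches any counter value, so $x^*\le L'$. Conversely, take a walk from $(u,x^*(u))$ that reaches a counter of at least $2nW'+1$. It gains more than $nW'$, which no simple path does. So loop erasure stops at a good lasso, and $L'(u)\le x^*(u)$. We output $\lceil x^*/N\rceil$.

*Optimal edges.* Let $F=V$. Since $x^*<b$, Lemma 8(d) gives each remaining vertex $u$ an edge $(u,v)$ with $x^*(u)+g'(u,v)\ge x^*(v)$. Following these edges from $u$ traces a lasso that is legal under $g'$ with credit $x^*(u)$. As above, it is legal under $g$ with credit $\lceil x^*(u)/N\rceil$. Its cycle has $g'(C)\ge0$, hence $g(C)\ge0$, so it can be repeated forever. ∎

### 5.2 Coverability

*Proof of Theorem 2.* For the first item, delete the vertices with no path to $q$. Put $b(q)=k$, and $b(v)=k+nW$ for all other $v$. Each $(v,b(v))$ covers $(q,k)$ along a simple path. So Lemma 18 and Theorem 5 give the required values.

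For the second item, apply Lemma 18 and Theorem 5 with $b\equiv nW$, using only the edges inside strongly connected components. Let $Z$ be the set of grounded vertices. By Lemma 8(b), $Z$ meets every cycle of positive gain.

From $(z,0)$ with $z\in Z$, we can reach a counter of at least $nW$ inside the component of $z$. We can then return to $z$ along a simple path and arrive with a positive counter. By repeating this, $(z,0)$ covers $(z,k')$ for every $k'$.

Take the whole graph again and delete the edges leaving $Z$. The weights $-g$ now have no negative cycle, so Lemma 6 gives a potential. Set $d(q)=-k$ and $d=\infty$ elsewhere. Run Lemma 7 with the maps
$$h_e(x)=\begin{cases}x-g(e)&\text{if }x-g(e)\le0,\\\infty&\text{otherwise.}\end{cases}$$
Each finite label is the negated counter of a legal walk. The maps are monotone and all edges end up satisfied, so no legal walk does better. Thus $-d(v)$ is the largest counter with which $v$ is reached in this graph.

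Finally, report $\infty$ for every vertex that is reachable in $G$ from some $z\in Z$ with $d(z)<\infty$. This is correct because the counter at $z$ can be made arbitrarily large. A legal walk to any other vertex avoids $Z$, so $d$ already gives the answer there. ∎

## 6 Nonexpansive Edge Maps

*Proof of Theorem 3.* Extend each $h_e$ by $h_e(x)=h_e(U)$ for $x>U$. Call an integer labeling $x$ *admissible* if $0\le x\le b$ and $x(v)\le h_e(x(u))$ for all edges $e=(u,v)$. Let $\bar x$ be the labeling that we have to compute. It is admissible, and by monotonicity it dominates every admissible labeling.

We maintain an admissible labeling $p$ with $\bar x\le p+2\theta$. Initially $p=0$, and $\theta$ is the largest power of two that is at most $U$. In one step, we use Theorem 5 to compute the solution $p'$ of the instance with floors $p$, ceilings $\min\{b,p+\theta\}$ and weights
$$w(e)=h_e(p(u)+\theta)-p(u)-\theta\qquad\text{for }e=(u,v).$$

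The labeling $p'$ is admissible. Indeed, $p(v)\le h_e(p(u))\le h_e(p'(u))$. Since $p'(u)\le p(u)+\theta$, nonexpansiveness also gives $p'(u)+w(e)\le h_e(p'(u))$. Now (1) yields $p'(v)\le h_e(p'(u))$.

Moreover, $\bar x\le p'+\theta$. To see this, let $z=\max\{p,\bar x-\theta\}$, which lies between the floors and the ceilings. For each edge,
$$\bar x(v)-\theta\le h_e(z(u)+\theta)-\theta\le h_e(p(u)+\theta)+z(u)-p(u)-\theta=z(u)+w(e).$$
So $z$ is feasible, and $z\le p'$.

We replace $p$ by $p'$ and halve $\theta$. After the step with $\theta=1$, we have $p\le\bar x\le p+1$. Start from the labels $\min\{b,p+1\}$ and relax unsatisfied edges, using the maps $h_e$, until none remain. The labels stay at least $\bar x$, so each drops at most once and this takes time $O(m)$. The result is admissible and hence equals $\bar x$. In total we made $O(\log U)$ calls to Theorem 5, with numbers of size $O(U)$. ∎

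We close with bounded batteries, where energy above a given capacity is lost and the charge must still stay nonnegative. The combination of the two rules can encode a problem for which we know no near-linear time algorithm.

**Proposition 19 (Bounded Batteries).** *Deciding whether every vertex of a simple undirected graph lies in a triangle reduces in linear time to single-pair reachability with a bounded battery.*

*Proof.* Let the graph have vertex set $\{1,\dots,n\}$, and use capacity $n$. Create vertices $s_1,\dots,s_{n+1}$, and vertices $i',i'',r_i$ for each $i\le n$. For each ordered pair $(i,j)$ of adjacent vertices, add three edges: $s_i\to j'$ with gain $i-n$, $i'\to j''$ with gain $0$, and $j''\to r_i$ with gain $-i$. Also add $r_i\to s_{i+1}$ with gain $n$ for each $i$. We ask whether $s_{n+1}$ is reachable from $s_1$ with a full battery.

A triangle through $i$ leads from $s_i$ with a full battery to $s_{i+1}$ with a full battery. Conversely, take a legal walk to $s_{n+1}$ and fix $i$. Consider its first visit to a vertex $r_j$ with $j\ge i$. The last vertex $s_a$ before that visit has $a\le i$, and the charge after leaving $s_a$ is at most $a$. Entering $r_j$ requires $j\le a$, so $a=i=j$. The three edges from $s_i$ to $r_i$ give a triangle through $i$. ∎
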